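# Nested Satellites and the Dimension of the Infinitely Renormalizable Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** The set of complex parameters $c$ for which $z^2+c$ is infinitely renormalizable is shown to have Hausdorff dimension strictly greater than one, in every neighborhood of every boundary point of the Mandelbrot set. The lower bound one is due to Lyubich. A tree of nested little Mandelbrot sets is built by repeated satellite bifurcation. The size of each step is estimated, independently of the level, by continuing inverse branches over unbranched regions. All parameters obtained are of bounded type.

**Contents**

0. Introduction
1. Hyperbolic Components, Satellites, and Little Mandelbrot Sets
2. Repelling Cycles of a Critically Periodic Polynomial
3. Invariant Quadratic Differentials and Unbranched Rectangles
4. The Size of a Satellite
5. The Dimension of the Infinitely Renormalizable Parameters

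## 0. Introduction

Write $P_c(z)=z^2+c$, and let $\mathcal M$ be the Mandelbrot set. The parameters left untreated by Yoccoz's puzzle are mainly the infinitely renormalizable ones, so it is natural to ask how many of them there are. We denote the set of these parameters by $\mathcal I$.

Shishikura [SHI] proved that $\partial\mathcal M$ has Hausdorff dimension two. Lyubich [LY1] raised the question of the size of $\mathcal I$ and proved that $\dim_H\mathcal I\ge1$. The value one has a simple origin. Near a Misiurewicz point, a little Mandelbrot set seen at scale $r$ has size about $r^2$, so copies of this kind recover half of Shishikura's dimension. To our knowledge, it has remained open whether $\mathcal I$ is any larger. We prove that it is: **there is an $s>1$ such that $\dim_H(\mathcal I\cap U)\ge s$ for every open set $U$ meeting $\partial\mathcal M$.**

The plan resembles that of Jiang [JI, §§4 and 7], who treats the renormalization level as an additional direction. One continues inverse branches over regions free of the critical orbit, obtains an estimate whose constant does not depend on the level, and repeats it down a tree of nested little Mandelbrot sets. In [JI] the estimate bounds a modulus from below, and the copies may be arbitrarily small. We need a different estimate, one that bounds the *size of the next copy* from below.

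In §1, we recall the facts we use about hyperbolic components and their satellites.

In §2, we show that a repelling cycle of a critically periodic polynomial cannot be too close to parabolic. The proof compares hyperbolic areas. Area counts on punctured spheres have recently been used for wandering domains and related problems; see [LIM] and the references there.

In §3, we consider cycles whose multipliers are near a fixed irrational rotation. We use the push-forward of quadratic differentials with double poles, a method due to Epstein [EPS] and Levin [LEV]. Levin's estimates for repelling cycles deteriorate with the period. We avoid this loss by working at a typical point of the cycle.

In §4, we prove that a $p/q$-satellite is smaller than its parent by a factor comparable to $1/q^2$, for $p/q$ in a fixed interval and for every parent. Asymptotic results of this kind go back to Guckenheimer and McGehee [GM]. Kapiamba [KAP] obtained two-sided bounds for limbs when the length of the continued fraction and the depth of nesting are bounded. Periodic and high type combinatorics are studied in [DLS] and [CS]. We need all depths at once, and a set of fractions over which $\sum 1/q^2$ diverges.

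In §5, we use this divergence to prove the main result, Theorem 6.

## 1. Hyperbolic Components, Satellites, and Little Mandelbrot Sets

Let $\mathbf D$ be the unit disk and let $D(x,r)$ be the disk of center $x$ and radius $r$. A constant is *absolute* if it depends on no parameter, component or period. The notation $x\asymp y$ means that $x/y$ lies between two positive absolute constants.

A *hyperbolic component of period $n$* is a component of the set of $c$ for which $P_c$ has an attracting cycle of exact period $n$ in $\mathbf C$. The following facts are classical.

**Theorem 1 [DH1, DH2, MI].** *Let $H$ be a hyperbolic component of period $n$.*

1. *The multiplier of the attracting cycle maps $H$ conformally onto $\mathbf D$. Its inverse $\gamma_H$ extends to a homeomorphism $\overline{\mathbf D}\to\overline H$. For $c\in H$, all other cycles in $\mathbf C$ are repelling.*
2. *Let $p/q\in(0,1)$ be in lowest terms, and let $b=\gamma_H(e^{2\pi ip/q})$. There is a component $H(p/q)$ of period $nq$ with $\gamma_{H(p/q)}(1)=b$, and it determines $H$ and $p/q$. Each point of the parabolic cycle of $P_b$ is a fixed point of $P_b^{\circ nq}$ of multiplicity $q+1$. For $c\in H(p/q)$ near $b$, it splits into one point of period $n$ and $q$ points of the attracting cycle.*
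3. *The component $H$ lies in a compact little copy $\mathcal M_H$ of $\mathcal M$, and $\mathcal M_{H(p/q)}\subset\mathcal M_H\setminus\{\gamma_H(1)\}$. If $n\geq 2$, then $P_c$ is renormalizable with period $n$ for all $c\in\mathcal M_H\setminus\{\gamma_H(1)\}$.*
4. *The points $\gamma_H(0)$, as $H$ varies, accumulate at every point of $\partial\mathcal M$.*

**Definition 1.** The *center* of $H$ is $c_H=\gamma_H(0)$. The *size* of $H$ is $r(H)=|\gamma_H'(0)|$. The component $H(p/q)$ is the *$p/q$-satellite* of $H$.

By Koebe's theorem,
$$D\big(c_H,\;r(H)/4\big)\subset H. \tag{1}$$

An infinitely renormalizable polynomial is of *bounded type* if the ratios of its successive renormalization periods are bounded.

## 2. Repelling Cycles of a Critically Periodic Polynomial

Suppose $0$ is periodic under $f=P_c$ with exact period $N=nq\ge2$. Let $O$ be another cycle, of exact period $n$ and multiplier $\lambda$. Then $|\lambda|>1$.

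Let $X$ be the complement in $\mathbf C$ of the critical orbit, and let $\pi:\mathbf D\to X$ be the universal covering. We use the hyperbolic metric of curvature $-1$, with distance $d$. The area of $X$ is $2\pi(N-1)$.

Put $G=f^{\circ N}$. Then $G^{-1}(X)\subset X$, and $G:G^{-1}(X)\to X$ is an unbranched covering. Call a holomorphic map $\kappa:\mathbf D\to\mathbf D$ a *lift* if $G\circ\pi\circ\kappa=\pi$.

For each $a\in\pi^{-1}(O)$ there is a unique lift $\iota_a$ fixing $a$, and $\iota_a'(a)=\lambda^{-q}$. Since $\iota_a$ is not the identity, $a$ is its only fixed point. For $\eta>0$, let
$$\Gamma_a=\{x\in\mathbf D\;|\;d(\iota_a(z),z)\le\eta\ \text{ whenever } d(z,x)\le1\}.$$
For a deck transformation $\sigma$ we have $\iota_{\sigma(a)}=\sigma\circ\iota_a\circ\sigma^{-1}$, so $\Gamma_{\sigma(a)}=\sigma(\Gamma_a)$.

**Lemma 1.** *There is an absolute $\eta>0$ such that the sets $\Gamma_a$, $a\in\pi^{-1}(O)$, are pairwise disjoint.*

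**Proof.** Suppose $x\in\Gamma_a\cap\Gamma_b$ with $a\ne b$, and normalize so that $x=0$. On $|z|\le1/3$ we have $\iota_a(z)=z+O(\eta)$ and $\iota_a'(z)=1+O(\eta)$. For small $\eta$, the map $\iota_a$ is univalent there and its image contains $D(0,1/4)$.

Let $\kappa$ be any lift with $\kappa(0)=O(\eta)$. The germ $\sigma=\iota_a^{-1}\circ\kappa$ at $0$ satisfies
$$\pi\circ\sigma=G\circ\pi\circ\iota_a\circ\sigma=G\circ\pi\circ\kappa=\pi.$$
So $\sigma$ is a deck transformation, $\sigma(0)=O(\eta)$, and $\kappa=\iota_a\circ\sigma$ on $\mathbf D$.

Take first $\kappa=\iota_b$. Since $\iota_b\neq\iota_a$, we get a nontrivial deck transformation moving $0$ by $O(\eta)$. Let $\tau$ be a nontrivial deck transformation with $|\tau(0)|$ minimal. Then $0<|\tau(0)|=O(\eta)$.

Take next $\kappa=\tau\circ\iota_a$. We get a deck transformation $\tilde\tau$ with $\tilde\tau(0)=O(\eta)$ and
$$\tau\circ\iota_a=\iota_a\circ\tilde\tau .$$
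Write $\tau(z)=(Az+B)/(\bar Bz+\bar A)$ with $|A|^2-|B|^2=1$. Since $\tau$ is not elliptic, $|\operatorname{Re}A|\ge1$, so $|\operatorname{Im}A|\le|B|$. Hence $\tau(z)-z=\tau(0)(1+O(|z|))$ for $|z|\le 1/3$. It follows that
$$\tilde\tau(0)\,(1+O(\eta))=\iota_a(\tilde\tau(0))-\iota_a(0)=\tau(\iota_a(0))-\iota_a(0)=\tau(0)\,(1+O(\eta)).$$
For small $\eta$ this gives $|\tau^{-1}(\tilde\tau(0))|<|\tau(0)|$. By minimality, $\tilde\tau=\tau$.

Thus $\tau$ commutes with $\iota_a$, and $\tau(a)\ne a$ is a second fixed point of $\iota_a$. This is a contradiction. ∎

We fix this $\eta$ and put $\delta=|1-\lambda^{-q}|$.

**Lemma 2.** *There are absolute constants $\delta_0,k_0>0$ such that $\operatorname{area}(\Gamma_a)\ge k_0/\delta$ whenever $\delta\le\delta_0$.*

**Proof.** Normalize so that $a=0$, and let $F(z)=1-\iota_a(z)/z$. By the Schwarz lemma, $\operatorname{Re}F>0$. Also $|F(0)|=\delta$.

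Since $|\sqrt F|\le\sqrt2\operatorname{Re}\sqrt F$, the mean of $|F|^{1/2}$ on any circle centered at $0$ is at most $\sqrt{2\delta}$. So $|F(x)|\le8\delta$ on at least half of each such circle.

For such a point $x$ and for $d(z,x)\le1$, the Schwarz–Pick lemma in the right half-plane gives $|F(z)|\le8e\delta$. Hence $|\iota_a(z)-z|\le8e\delta$, while $1-|z|\asymp1-|x|$. Therefore $x\in\Gamma_a$ as soon as $1-|x|\ge K\delta$, where $K$ is a large absolute constant.

If $\delta\le\delta_0=1/(4K)$, then $\Gamma_a$ contains half of each circle in the annulus $K\delta\le1-|x|\le2K\delta$. The hyperbolic area of this annulus is comparable to $1/\delta$. ∎

**Theorem 2.** *There is an absolute $k_1\in(0,1)$ such that $|\lambda^q-1|\ge k_1/q$.*

**Proof.** Since $|\lambda^q-1|\ge\delta$, we may assume $\delta\le\delta_0$. Choose one point $a_j\in\mathbf D$ over each of the $n$ points of $O$. By Lemma 1 and equivariance, $\pi$ is injective on the disjoint union of the sets $\Gamma_{a_j}$. By Lemma 2,
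$$nk_0/\delta\le2\pi(nq-1).$$
Thus $\delta\ge k_0/(2\pi q)$. ∎

## 3. Invariant Quadratic Differentials and Unbranched Rectangles

For a polynomial $g$ and a quadratic differential $\psi(z)\,dz^2$, the push-forward is
$$g_*\psi(z)=\sum_{g(x)=z}\frac{\psi(x)}{g'(x)^2}.$$
The next lemma is Levin's formula [LEV]. We include its short proof.

**Lemma 3.** *Let $O=\{z_1,\dots,z_n\}$ be a cycle of $f=P_c$ with multiplier $\lambda\ne0,1$, and let $\dot\lambda=d\lambda/dc$. There are numbers $A_j$ such that*
$$\psi_O(z)=\sum_{j=1}^n\Big(\frac1{(z-z_j)^2}+\frac{A_j}{z-z_j}\Big)
\qquad\text{satisfies}\qquad
f_*\psi_O=\psi_O-\frac{\dot\lambda}{\lambda}\cdot\frac1{z-c}.$$

**Proof.** For $x\ne0$, a direct calculation gives
$$f_*\frac1{z-x}=\frac1{2x}\Big(\frac1{z-f(x)}-\frac1{z-c}\Big).$$
Differentiating in $x$, we get
$$f_*\frac1{(z-x)^2}=\frac1{(z-f(x))^2}-\frac1{2x^2}\Big(\frac1{z-f(x)}-\frac1{z-c}\Big).$$
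Index the cycle so that $f(z_j)=z_{j+1}$. Since $\lambda\ne1$, the cyclic system
$$A_{j+1}=\frac{A_j}{2z_j}-\frac1{2z_j^2}$$
has a solution. For it, $f_*\psi_O=\psi_O-(\sum A_j)/(z-c)$.

Now $\dot z_{j+1}=2z_j\dot z_j+1$, so
$$\sum A_{j+1}\dot z_{j+1}=\sum(A_j-1/z_j)\dot z_j+\sum A_{j+1}.$$
Hence $\sum A_j=\sum\dot z_j/z_j=\dot\lambda/\lambda$. ∎

Fix once and for all a real number $\alpha$ with $\alpha/2\pi$ irrational, and let $\lambda_*=e^{i\alpha}$.

**Theorem 3.** *There is an absolute $\epsilon\in(0,1/2)$, with $1\notin D(\lambda_*,\epsilon)$, such that the following holds for all $c$ and all $n$. The polynomial $P_c$ has at most one cycle of exact period $n$ with multiplier in $D(\lambda_*,\epsilon)$, and for such a cycle $\dot\lambda\ne0$.*

**Proof.** Suppose the statement fails for a sequence $\epsilon=\epsilon_\nu\to0$. All the objects below depend on $\nu$, which we omit from the notation. Limits are taken as $\nu\to\infty$, and we pass to subsequences freely.

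By Lemma 3, there is a differential
$$\psi=\psi_{O_1}+t\,\psi_{O_2},\qquad |t|\le1,\qquad f_*\psi=\psi .$$
Here $O_1$ and $O_2$ are distinct cycles of period $n$ with multipliers $\lambda_1,\lambda_2\in D(\lambda_*,\epsilon)$. If some such cycle has $\dot\lambda=0$, we take it as $O_1$ and omit the second term.

If $\psi=b_1/z+b_2/z^2+\cdots$ at infinity, then $f_*\psi=b_2/(2z^2)+O(z^{-3})$. So $b_1=b_2=0$, and the differential has at most a simple pole at $\infty$. Its finite poles are double and are fixed by $g=f^{\circ n}$. Its zeros have total order at most $4n-3$.

**Step 1: the loss of mass.** For $g(x)=z$, let $\theta_x=\psi(x)/(g'(x)^2\psi(z))$. Since $g_*\psi=\psi$, these numbers have sum one. Hence
$$E(z)=\sum_{g(x)=z}|\theta_x|-1\ \ge\ 0 .$$

Let $V$ be the union of the disks of a small radius $r$ about the finite poles. A change of variables gives
$$\int_{\mathbf C\setminus V}E\,|\psi|=\int_{\mathbf C\setminus g^{-1}(V)}|\psi|-\int_{\mathbf C\setminus V}|\psi| .$$
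The component of $g^{-1}(V)$ at a point of $O_k$ is asymptotically a disk of radius $r/|\lambda_k|$. The other components shrink to points where $\psi$ is holomorphic. Letting $r\to0$, we get
$$\int_{\mathbf C}E\,|\psi|=2\pi n\big(\log|\lambda_1|+|t|\log|\lambda_2|\big)\le4\pi n\epsilon. \tag{2}$$

**Step 2: a typical pole.** We use the local structure of trajectories of a quadratic differential (see [STR]). Near each $z_j\in O_1$ there is a coordinate $w$ in which the differential is $dw^2/w^2$. Put $\zeta=\log w\in\mathbf C/2\pi i\mathbf Z$. We call $\operatorname{Im}\zeta\in\mathbf R/2\pi\mathbf Z$ the *height* of $\zeta$.

The curves of constant height are horizontal trajectories issuing from $z_j$. Follow each of them at unit speed, stopping only if it reaches a zero of $\psi$ or the point $\infty$. A point of order $m\geq -1$ has $m+2$ horizontal prongs. So, over all $j$, at most $3(4n-3)+2<12n$ of these trajectories stop.

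We obtain holomorphic maps
$$\phi_j:\Omega_j\to\mathbf C,\qquad \psi(\phi_j)\,(\phi_j')^2=1 .$$
Here $\Omega_j$ is the cylinder with one horizontal slit for each trajectory that stops. The slit runs from the stopping point, its *tip*, to $+\infty$. These maps have two properties.

**(a)** *Each point of $\mathbf C$ has at most two preimages under all the $\phi_j$ together.*

**(b)** *Each $\phi_j$ is injective on every rectangle in $\Omega_j$ with sides parallel to the axes and vertical side shorter than $2\pi$.*

Indeed, two preimages $\zeta,\zeta'$ of one point are related locally by $\zeta+u\mapsto\zeta'\pm u$. If the sign is $+$, following the trajectory back to its pole shows that the two preimages coincide. This proves (a). If the sign is $-$ and both points lie in one rectangle, then $\phi_j(\zeta+u)=\phi_j(\zeta'-u)$ along the segment joining them. Then $\phi_j'$ vanishes at the midpoint, which is impossible. This proves (b).

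Call a point of $\Omega_j$ *marked* if $\phi_j$ maps it to a critical value of $g$. There are at most $n$ critical values, so by (a) there are at most $2n$ marked points in all. By (a) and (2),
$$\sum_j\int_{\Omega_j}E\circ\phi_j\le8\pi n\epsilon,$$
where the integrals are taken with respect to Euclidean area in $\zeta$.

Fewer than $n/4$ indices can exceed four times the average bound in any one of these three counts. So we can choose $j$ such that $\Omega=\Omega_j$ and $\phi=\phi_j$ satisfy
$$\#\{\text{slits}\}\le48,\qquad\#\{\text{marked points}\}\le8,\qquad\int_\Omega E\circ\phi\le32\pi\epsilon. \tag{3}$$

There is at least one slit. Otherwise $w\mapsto\phi(\log w)$ would extend to an entire function of valence at most two, hence a polynomial. Then $|\psi|$ would not be integrable near $\infty$.

**Step 3: the inverse branch.** A *branch* on a subdomain of $\Omega$ is a holomorphic map $h$ with $g\circ h=\phi$. It omits the finite poles of $\psi$, since $\phi$ omits them and $g$ fixes them. So $\theta=\psi(h)(h')^2$ is holomorphic. Its value at $\zeta$ is the number $\theta_{h(\zeta)}$ of Step 1. Therefore
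$$|\theta|+|1-\theta|-1\le E\circ\phi\quad\text{almost everywhere.}$$

Consider branches defined on one fixed domain for all large $\nu$. By (3) and the sub-mean value inequality, the functions $\theta$ are locally bounded. Every limit function takes its values in $[0,1]$, and so is constant. Thus:

**(c)** *If $\theta\to1$ on an open subset of the domain, then $\theta\to1$ locally uniformly on the whole domain.*

From now on, $h$ is the branch near $\operatorname{Re}\zeta=-\infty$ given by the local inverse of $g$ fixing $z_j$. Take the largest left half-cylinder in $\Omega$ to which $h$ extends. After a real translation of $\zeta$, it is $\{\operatorname{Re}\zeta<0\}$.

As a function of $w=e^\zeta$, the function $\theta$ is holomorphic in $\mathbf D$ and equals $1$ at $w=0$. By the mean value property, its constant limit is $1$. The Schwarz lemma then gives
$$|\theta-1|\le o(1)\,e^{\operatorname{Re}\zeta}\qquad\text{uniformly for }\operatorname{Re}\zeta\le-1. \tag{4}$$

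We may assume that the numbers of tips and of marked points are constant, and that each of these points converges or leaves every compact set. Let $A\subset\mathbf R/2\pi\mathbf Z$ be the finite set of heights of the limits of the convergent tips. The other tips have real parts tending to $+\infty$.

**Step 4: rectangles are unbranched.** Let $y\notin A$ and $T>0$. Choose a closed rectangle
$$R=\{x_0\le\operatorname{Re}\zeta\le x_1,\ |\operatorname{Im}\zeta-y|\le\beta\},$$
with $-2<x_0<-1$, $x_1>T$ and $0<\beta<1$, subject to two conditions:

- the interval $[y-\beta,y+\beta]$ misses $A$;
- the boundary $\partial R$ contains no limit of marked points.

For large $\nu$, a fixed neighborhood of $R$ lies in $\Omega$, and a fixed neighborhood of $\partial R$ has no marked point. We claim that, for large $\nu$, *the branch $h$ extends over $R$, and $\theta\to1$ uniformly on $R$.*

Continue $h$ from the left side of $R$ to the right side, once along the top and once along the bottom. By (c), the functions $\theta^+$ and $\theta^-$ of these two continuations both tend to $1$. Suppose the continuations were different on a fixed neighborhood of the right side. Then we would have
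$$E\circ\phi\ge|\theta^+|+|\theta^-|-1\to1$$
there, contrary to (3). So $h$ is single-valued near $\partial R$.

By (b), the polynomial $g$ maps the Jordan curve $h(\partial R)$ bijectively onto the Jordan curve $\phi(\partial R)$. By the argument principle, it maps the inside of the first conformally onto the inside of the second. Thus $h$ extends over $R$. The maximum principle gives $\theta\to1$ uniformly on $R$, and the claim follows.

**Step 5: the contradiction.** We first show that $A$ is not empty. By maximality of the half-cylinder, the circle $\operatorname{Re}\zeta=0$ contains a tip or a point across which $h$ does not extend. Let $y$ be a limit of the heights of these points. By Step 4, $y\in A$.

Next we show that $y\notin A$ implies $y-\alpha\notin A$. Given $T$, take $R$ as in Step 4, and consider the half-strip
$$S=\{\operatorname{Re}\zeta\le x_1,\ |\operatorname{Im}\zeta-y|\le\beta\}.$$
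Near $-\infty$ we have $h=\phi\circ\sigma$, where $\sigma(\zeta)=\zeta-\log\lambda_1+O(e^\zeta)$ and $(\sigma')^2=\theta$. Here $\log\lambda_1\to i\alpha$. Extend $\sigma$ to $S$ as a primitive of $\sqrt\theta$. By (4) and Step 4,
$$\sigma(\zeta)-(\zeta-i\alpha)\to0\qquad\text{uniformly on }S.$$

By Rouché's theorem, for large $\nu$ the map $\sigma$ has a holomorphic inverse on
$$S'=\{\operatorname{Re}\zeta<T-1,\ |\operatorname{Im}\zeta-(y-\alpha)|<\beta/2\}.$$
The map $h\circ\sigma^{-1}:S'\to\mathbf C$ agrees with $\phi$ near $-\infty$ and pulls our differential back to $d\zeta^2$. So no trajectory stops in $S'$. Since $T$ is arbitrary, no convergent sequence of tips has limiting height $y-\alpha$.

We have shown that $A$ is finite and nonempty, and that $A+\alpha\subset A$. This is impossible because $\alpha/2\pi$ is irrational. ∎

## 4. The Size of a Satellite

Let $\epsilon$ be as in Theorem 3, and write $B_t=D(\lambda_*,t\epsilon)$.

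**Theorem 4.** *For every hyperbolic component $H$, the map $\gamma_H$ extends from $B_1\cap\mathbf D$ to a univalent map on $B_1$. For distinct $\lambda,\lambda'\in B_{1/2}$,*
$$|\gamma_H(\lambda)-\gamma_H(\lambda')|\asymp r(H)\,|\lambda-\lambda'|
\qquad\text{and}\qquad
|\gamma_H(\lambda)-c_H|=O(r(H)), \tag{5}$$
*with absolute constants.*

**Proof.** Let $n$ be the period of $H$. Consider the set of pairs $(c,z)$ with $P_c^{\circ n}(z)=z$ and $(P_c^{\circ n})'(z)\in B_1$. Since $1\notin B_1$, this set is locally a graph over $c$, and the exact period of $z$ is locally constant on it. Let $Y$ be the open and closed part on which the exact period is $n$.

For $|c|$ large, all periodic points satisfy $|z|>2$, so all multipliers have modulus greater than $4$. For bounded $c$, the periodic points are bounded. Hence the multiplier map $Y\to B_1$ is proper. By Theorem 3 it is a local isomorphism, so it is a covering of the disk $B_1$.

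The sheet containing a point of the attracting cycle of $P_{\gamma_H(\lambda)}$, for $\lambda\in B_1\cap\mathbf D$, gives the extension. If the extension took the same value $c$ twice, then $P_c$ would have two cycles of period $n$ with multipliers in $B_1$. Theorem 3 excludes this.

Finally, $\gamma_H$ is univalent on $\mathbf D$ and on $B_1$, and the fixed point $(1-\epsilon/4)\lambda_*$ of the plane lies in $\mathbf D\cap B_{1/2}$. Koebe's distortion theorem in these two disks gives (5). ∎

**Theorem 5.** *There are absolute constants $C>1$ and $q_0$ with the following property. Let $H$ be any hyperbolic component. Let $q\ge q_0$, let $\omega=e^{2\pi ip/q}\in B_{1/4}$, and let $H'=H(p/q)$. Then*
$$\frac1{Cq^2}\le\frac{r(H')}{r(H)}\le\frac C{q^2}
\qquad\text{and}\qquad
|c_{H'}-c_H|\le C\,r(H).$$

**Proof.** Let $b=\gamma_H(\omega)$. Since $\omega\ne1$, the cycle of period $n$ and its multiplier $\lambda(c)$ are holomorphic near $b$. There we have
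$$c=\gamma_H(\lambda(c)). \tag{6}$$
This cycle is repelling for $c\in H'$, and it continues holomorphically over the simply connected domain $H'$. For $u\in\mathbf D$, define
$$L(u)=\log\frac{\lambda(\gamma_{H'}(u))}{\omega},\qquad W(u)=\frac1{q^2L(u)},$$
with the branch for which $L(u)\to0$ as $u\to1$. Both functions have positive real part.

Consider the $q+1$ fixed points of $P_c^{\circ nq}$ in Theorem 1(2), for $c=\gamma_{H'}(u)$. The sum of their holomorphic indices is
$$\frac1{1-e^{qL(u)}}+\frac q{1-u}.$$
This sum is given by a contour integral, so it stays bounded as $u\to1$. Therefore $(1-u)W(u)\to1$. The Herglotz measure of $W$ thus has mass $1/2$ at $1$, and
$$\operatorname{Re}W(u)\ge\frac12\cdot\frac{1-|u|^2}{|1-u|^2}. \tag{7}$$

Let $\Delta$ be the horodisk on which the right side of (7) exceeds $1/7$. It contains $[0,1)$ and $\overline{D(0,1/2)}$. On $\Delta$ we have $|L|\le7/q^2$. Choose $q_0\geq 2$ so large that $\omega e^{L}\in B_{1/2}$ on $\Delta$. By analytic continuation of (6),
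$$\gamma_{H'}(u)=\gamma_H\big(\omega e^{L(u)}\big),\qquad u\in\Delta. \tag{8}$$

By (5) and (8), we have $|\gamma_{H'}(u)-b|=O(r(H)/q^2)$ for $|u|\le1/2$. Cauchy's estimate gives the upper bound for $r(H')$. Taking $u=0$ in (8) and using (5) gives the bound for $|c_{H'}-c_H|$.

For the lower bound, apply Theorem 2 at the center of $H'$. It gives $|e^{qL(0)}-1|\ge k_1/q$. By (7), $|qL(0)|\le2/q\le1$, so
$$|L(0)|\ge\frac{k_1}{2q^2}.$$
On the other hand, (7) gives an absolute $u_1\in(0,1)$ with
$$|L(u_1)|\le\frac{k_1}{4q^2}.$$
By (5) and (8), the distance $|\gamma_{H'}(u_1)-\gamma_{H'}(0)|$ is at least an absolute multiple of $r(H)/q^2$. By Koebe's growth theorem, it is at most $r(H')\,u_1/(1-u_1)^2$. This proves the lower bound. ∎

## 5. The Dimension of the Infinitely Renormalizable Parameters

We now repeat the step of Theorem 5 at every renormalization level.

**Theorem 6.** *There is an absolute $s>1$ with the following property. For every open set $U$ meeting $\partial\mathcal M$, there is a compact set $\Upsilon\subset U\cap\partial\mathcal M$ such that*

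1. *$P_c$ is infinitely renormalizable of bounded type for every $c\in\Upsilon$;*
2. *$\dim_H\Upsilon\ge s$.*

**Proof.** Increase $q_0$ so that $C/q_0^2\le1/2$. Consider the fractions $p/q$ with $q\ge q_0$ and $e^{2\pi ip/q}\in B_{1/4}$. Every irrational number in the corresponding open interval is within $1/q^2$ of infinitely many of them. By the Borel–Cantelli lemma, $\sum1/q^2$ diverges over these fractions.

So there is a finite set $\mathcal F$ of them with $\sum_{\mathcal F}(Cq^2)^{-1}>1$. By continuity, there is an $s>1$ with
$$\sum_{p/q\in\mathcal F}(Cq^2)^{-s}\ge1. \tag{9}$$
Let $Q$ be the largest denominator in $\mathcal F$, and let $\beta=1/(CQ^2)$.

Given a hyperbolic component $H_0$, form the tree with root $H_0$ in which the children of a vertex $H$ are the satellites $H(p/q)$, $p/q\in\mathcal F$. By Theorem 1(2), distinct vertices are distinct components, and so they are disjoint.

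Along an infinite path $H_0,H_1,H_2,\dots$, Theorem 5 gives
$$\beta\le r(H_{k+1})/r(H_k)\le1/2 .$$
The centers therefore converge to a point $c$, and
$$|c-c_{H_k}|\le2C\,r(H_k)\qquad\text{for all }k. \tag{10}$$
Let $\Upsilon$ be the set of these limit points. It is a continuous image of the space of paths, so it is compact. It lies in $\partial\mathcal M$, because the roots $\gamma_{H_{k+1}}(1)$ converge to $c$ as well, by (5).

By Theorem 1(3), the point $c$ belongs to every $\mathcal M_{H_k}$ and differs from every $\gamma_{H_k}(1)$. So $P_c$ is infinitely renormalizable. The ratio of the periods of $H_{k+1}$ and $H_k$ is at most $Q$. This proves (1).

Choose a point of $U\cap\partial\mathcal M$. By Theorem 1(4), we can take $c_{H_0}$ arbitrarily close to it. Then $r(H_0)$ is arbitrarily small, by the inclusion (1) of §1. By (10), we can arrange that $\Upsilon\subset U$.

To estimate the dimension, give $H_0$ mass one. Divide the mass $m(H)$ of each vertex among its children $H'$ in proportion to $r(H')^s$. By Theorem 5 and (9), we have $\sum_{H'}r(H')^s\ge r(H)^s$. By induction,
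$$m(H)\le\big(r(H)/r(H_0)\big)^s. \tag{11}$$
These masses define a probability measure on paths. Let $\mu$ be its image on $\Upsilon$.

For $0<\rho<r(H_0)$, let $\mathcal S_\rho$ be the set of vertices of size at most $\rho$ whose parents have size greater than $\rho$. Every path meets $\mathcal S_\rho$ exactly once, and every $H\in\mathcal S_\rho$ has $r(H)\ge\beta\rho$.

Suppose a path through $H\in\mathcal S_\rho$ has its limit in a disk $D(x,\rho)$. By (10), the disk $D(c_H,\beta\rho/4)\subset H$ lies in $D(x,(2C+2)\rho)$. These small disks are disjoint for distinct $H$. Comparing areas, there are at most $16(2C+2)^2/\beta^2$ such vertices. By (11),
$$\mu(D(x,\rho))\le\frac{16(2C+2)^2}{\beta^2\,r(H_0)^s}\;\rho^s .$$
The mass distribution principle gives $\dim_H\Upsilon\ge s$. ∎

The *main molecule* is the closure of the union of the main cardioid and all its iterated satellites.

**Corollary 1.** *The boundary of the main molecule has Hausdorff dimension at least $s>1$. Moreover, there is a $k>0$ such that, for all small $\rho$, at least $k\rho^{-s}$ hyperbolic components in the main molecule contain a disk of radius $\rho$.*

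**Proof.** Take $H_0$ to be the main cardioid. Then $\Upsilon$ lies in the molecule and in $\partial\mathcal M$, hence in the boundary of the molecule. By (11), the set $\mathcal S_\rho$ has at least $(r(H_0)/\rho)^s$ elements. Each of them contains a disk of radius $\beta\rho/4$. ∎

Dudko and Lyubich [DL] proved that every infinitely renormalizable quadratic polynomial of bounded type has *a priori* bounds. They deduced that its Julia set is locally connected, and that $\mathcal M$ is locally connected at its parameter. The passage from unbranched bounds to local connectivity of the Julia set is [JI, Theorem 16]. With their result, which is not used elsewhere in this article, Theorem 6 has the following consequence.

**Corollary 2.** *In every neighborhood of every point of $\partial\mathcal M$, the infinitely renormalizable parameters at which both the Julia set and the Mandelbrot set are locally connected form a set of Hausdorff dimension greater than one.*

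**Remark 1.** Theorem 3 is proved by compactness, so we obtain no numerical value for $s$. The argument gives no upper bound for $\dim_H\mathcal I$.

## References

[CS] D. Cheraghi and M. Shishikura, *Satellite renormalization of quadratic polynomials*, arXiv:1509.07843.

[DH1] A. Douady and J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. Orsay, 1984–85.

[DH2] A. Douady and J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985).

[DL] D. Dudko and M. Lyubich, *MLC at Feigenbaum points*, arXiv:2309.02107.

[DLS] D. Dudko, M. Lyubich and N. Selinger, *Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters*, J. Amer. Math. Soc. 33 (2020).

[EPS] A. Epstein, *Infinitesimal Thurston rigidity and the Fatou–Shishikura inequality*, Stony Brook IMS preprint, 1999.

[GM] J. Guckenheimer and R. McGehee, *A proof of the Mandelbrot $N^2$ conjecture*, Institut Mittag-Leffler report, 1984.

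[JI] Y. Jiang, *The renormalization method and quadratic-like maps*, arXiv:math/9511208.

[KAP] A. Kapiamba, *An optimal Yoccoz inequality for near-parabolic quadratic polynomials*, arXiv:2103.03211.

[LEV] G. Levin, *Multipliers of periodic orbits of quadratic polynomials and the parameter plane*, Israel J. Math. 170 (2009).

[LIM] W. R. Lim, *Wandering continua, renormalization, and Lebesgue measure on Julia sets*, arXiv:2611.05949.

[LY1] M. Lyubich, *How big is the set of infinitely renormalizable quadratics?*, Amer. Math. Soc. Transl. Ser. 2, 184 (1998).

[MI] J. Milnor, *Periodic orbits, external rays and the Mandelbrot set: an expository account*, Astérisque 261 (2000).

[SHI] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998).

[STR] K. Strebel, *Quadratic Differentials*, Springer, 1984.
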